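# Location of the sign problem transition in tensor networks at fixed bond dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chen, Jiang, Hangleiter, and Schuch found that shifting the entries of a random tensor network by $\lambda\approx1/D$ takes its boundary state from a volume law to a boundary law. Their evidence was numerical, supported by a four-copy average which is uncontrolled for large systems at fixed bond dimension $D$. We prove both laws for every sufficiently large fixed $D$ and arbitrarily large lattices, and locate the transition to the next order,
$$\lambda D=1+\frac1{\beta D^2}+O(D^{-7/3}),$$
where $\beta=1$ for real and $\beta=2$ for complex tensors. The correction has the opposite sign to the one suggested by the four-copy model. Below the transition, the entanglement per cut bond is within a constant of its maximum $\log D$. Above it, the entanglement is bounded and boundary matrix product states of polynomial size exist.

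## I. Introduction

### A. Motivation

A two-dimensional tensor network is usually contracted by approximating the state on its open boundary with a matrix product state (MPS). Gray and Chan observed that approximate contraction of random networks becomes much easier when the entries have a positive mean [2]. Chen, Jiang, Hangleiter, and Schuch traced this to an entanglement transition at a mean as small as $1/D$ [1]. They explained it by averaging the numerator and the denominator of the purity separately. This step is controlled when $D$ grows with the system [3], but not in the thermodynamic limit at fixed $D$.

The rigorous results closest to this problem concern other regimes. Jiang et al. gave a quasi-polynomial contraction algorithm for $\lambda\gtrsim1/D$, provided $D$ is at least of the order of the number of sites [4]. McGinley, Ho, and Malz proved lower bounds on measurement-induced entanglement at constant $D$, for unbiased networks with Born weights [5]. Cheng proved efficient contraction of random PEPS norms at fixed dimensions, using their traced physical legs [6]. Thresholds in $D$ for unbiased networks have been studied by replica continuation [7,8]. To our knowledge, the bias-driven transition has not been proved at fixed $D$, nor located beyond leading order.

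### B. Results

Place independent tensors $G_v+\lambda$ on $\Lambda=\{1,\dots,W\}\times\{1,\dots,H\}$, with $H\ge2W$. The shift $\lambda\geq0$ is added to every entry. The tensor $G_v$ is either $D^2$ times a Haar-random unit vector, as in Ref. [1], or has independent standard Gaussian entries. It may be real ($\beta=1$) or complex ($\beta=2$).

Leave the $H$ legs on the right open, and fix all other dangling legs to their first value. This defines the boundary state $\psi$. Split it into the rows up to $y$ (side $\mathcal A$) and the rest (side $\mathcal B$). Let $p_1\ge p_2\ge\dots$ be the normalized Schmidt probabilities, $S_\alpha$ the Rényi entropies, and $\tau(\chi)=\sum_{j>\chi}p_j$. Put
$$\mu=\lambda D,\qquad \mu_*=1+\frac1{\beta D^2}.$$

**Theorem.** *There are absolute constants $D_0$, $C$, and $0<\alpha<1$ such that the following holds for all $D\ge D_0$.*

*(a) If $\mu\le\mu_*-D^{-7/3}$, $W\ge D^3$, and $W\le y\le H-W$, then*
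$$S_2\ge W(\log D-C)\tag{1}$$
*holds in expectation, and also with probability at least $1-e^{-W/D^3}$.*

*(b) If $\mu\ge\mu_*+D^{-7/3}$, then for all $W$, $y$, and $\chi$,*
$$\mathbb E\,S_\alpha\le D^{5/2},\qquad \mathbb E\,\tau(\chi)\le e\,\chi^{-1/D^3}.\tag{2}$$

Each realization is normalized before averaging. Since $S_2\le S_1\le S_\alpha\le W\log D$, both laws hold for the von Neumann entropy, and (1) is optimal up to the constant. In particular, the point $\lambda=1/D$ lies inside the volume-law phase.

The proof keeps one entry of each tensor fixed and averages the others, which gives a random-field Ising model. Section III shows that individual networks follow this average with an error of $o(D^{-2})$ per site in the free energy near the transition. Sections IV and V derive the two laws.

## II. Setup

Throughout, $c,C$ are positive absolute constants which may change from line to line, and $D$ is large. For $U\subset\mathbb Z^2$, let $\partial U$ be the set of edges with exactly one end in $U$. Then $2|U|-|\partial U|/2$ edges lie inside $U$, and $2|U|+|\partial U|/2$ edges touch it. A finite set is *solid* if its complement is connected. We write $\phi_U$ for the network on $U$ with all its outer legs open.

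Rotate each bond by a real orthogonal matrix which takes $(1,\dots,1)/\sqrt D$ to $|0\rangle$. An edge is *excited* if its index is nonzero. The closed legs of $\Lambda$ now carry a unit vector whose squared overlap with $|0\rangle$ is $1/D$. Up to an irrelevant scalar, each tensor is
$$A_v=a_v|0000\rangle+X_v,\qquad a_v=(\mu D+g_v)/r_v .$$
Here $g_v$ is the $0000$ entry of the rotated $G_v$, and $r_v\sqrt{D^4-1}$ is the norm of its other entries. In all four ensembles, $X_v$ is uniform on the sphere of radius $\sqrt{D^4-1}$ orthogonal to $|0000\rangle$, and is independent of $a_v$. We write $\mathbb E_U$ for the average over the $X_v$ with $v\in U$, **with all $a_v$ fixed**.

Define the field $h_v=\log(|a_v|^2/D^2)$, and put $h(U)=\sum_{v\in U}h_v$. For $\mu\ge1/2$, Appendix A gives
$$\bar h:=\mathbb Eh_v=2\log\mu-\frac{2/\beta-1}{\mu^2D^2}+O(D^{-4}).\tag{3}$$
Thus $\mu_*$ solves $\bar h=D^{-2}$ up to $O(D^{-4})$. We choose a length $\ell$, a margin $\epsilon$, and a reference field $\tilde h$ as follows.

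| Regime | Range of $\mu$ | $\ell$ | $\epsilon$ | $\tilde h_v$ |
|---|---|---|---|---|
| above | $\mu\ge\mu_*+D^{-7/3}$ | $\lfloor D^{12/5}\rfloor$ | $D^{-7/3}$ | $h_v-\bar h+D^{-2}+\epsilon$ |
| just below | $1-D^{-1/2}\le\mu\le\mu_*-D^{-7/3}$ | $\lfloor D^{12/5}\rfloor$ | $D^{-7/3}$ | $h_v-\bar h+D^{-2}-\epsilon$ |
| far below | $\mu<1-D^{-1/2}$ | $D$ | $D^{-1/2}$ | $D^{-2}-\epsilon$ |

In all cases $\epsilon\ell\ge D^{1/16}$. We tile $\Lambda$ by a grid of *blocks* with sides between $\ell$ and $2\ell$. The letter $Q$ always denotes a rectangle with sides between $\ell/2$ and $6\ell$, so that $|U|\le3\ell|\partial U|$ for $U\subset Q$.

In the first two regimes, call $Q$ *regular* if
$$|h_v-\bar h|\le D^{-3/4},\qquad \big|h(U)-\bar h|U|\big|\le|\partial U|\qquad(v\in Q,\ U\subset Q).\tag{4}$$
Far below, call it regular if $h_v\le-\epsilon$ on $Q$. On a regular rectangle $|\tilde h_v|\le D^{-1/2}$. Moreover, $\tilde h\le h$ above the transition and $\tilde h\ge h$ below it.

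Appendix A shows that $Q$ is regular with probability at least $1/2$. It also proves two elementary tools.

**(T1)** If $f\not\equiv0$ is an affine, vector-valued function of $X_v$, then $\xi=\|f\|^2/\mathbb E_v\|f\|^2$ satisfies $\mathbb E_v\xi^{-1/4}\le C$ and $\mathbb E_v\xi^p\le C_p$ for $p\geq1$.

**(T2)** Let $F$ depend on $O(\ell^2)$ independent variables. Suppose that resampling any one, with the others fixed, changes $F$ by an amount $\Delta$ with $\mathbb Ee^{c|\Delta|}\le C$. Then $\mathbb Ee^{k(F-\mathbb EF)/\ell}\le C_k$ for each fixed real $k$. In particular, the mean and median differ by $O(\ell)$.

Call a function $\zeta\ge0$ of $(a_v)_{v\in Q}$ *tame* if $\zeta\le C\ell$ whenever $Q$ is regular, and changing one $a_v$ changes $\zeta$ by at most $C(1+|h_v-h_v'|)$. By (T2), tame functions satisfy
$$\mathbb E\,e^{k\zeta/\ell}\le C_k .\tag{5}$$

## III. Randomness average and effective model

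### A. Random-field Ising model

For values $x,x'$ of the four indices at $v$,
$$\mathbb E_v\,A_v(x)\overline{A_v(x')}=\delta_{xx'}c_v(x),\qquad c_v(x)=1+(|a_v|^2-1)\,\mathbf 1[x=0000].\tag{6}$$
An averaged squared norm is therefore a sum of nonnegative terms. Choosing one of the two terms of $c_v$ at each site gives an Ising model, as in Ref. [4], but now with a random field.

This model indicates where the transition lies. The positive phase, in which the indices vanish, has weight $|a_v|^2$ per site. The phase with free indices has weight about $D^2(1+D^{-2})$ per site, where the correction comes from single sites whose indices vanish. The two balance at $\bar h=D^{-2}$.

For the precise bounds, let $Q$ be regular, replace $|a_v|^2$ by $D^2e^{\tilde h_v}$, and put $u_v=e^{\tilde h_v}-D^{-2}$. A site taking the second term of $c_v$ then has weight $D^2u_v$ and forces its indices to zero. Let $U$ be the set of sites taking the favored term, which is the second above the transition and the first below it. For solid $V\subset Q$ and $U\subset V$, define
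$$\omega_V(U)=D^{-|\partial U|/2}\times\begin{cases}e^{-\tilde h(V)}\prod_{v\in U}u_v&\text{above},\\ e^{-|V|/D^2}\prod_{v\in V\setminus U}u_v&\text{below}.\end{cases}$$

Let $P\subset Q$ be at distance at least $\ell/2$ from the complement of $Q$, and let $\mathcal L$ be a union of at most two rows and two columns. Put
$$J(U)=\#\{e\in\partial U\text{ touching }P\}+|(P\cap\mathcal L)\setminus U| .$$
Appendix B proves
$$\sum_{U\subset V}\omega_V(U)\le C^{|\partial V|},\tag{7}$$
$$\sum_{U\subset Q}\omega_Q(U)\,D^{J(U)/10}\le C^{\ell+|P|}D^{-|\partial Q|/2}.\tag{8}$$

Take $P=\emptyset$ for now. Above the transition, we may pass to the reference field because $c_v/|a_v|^2$ is nonincreasing in $|a_v|$. Hence
$$\frac{\mathbb E_Q\|\phi_Q\|^2}{\prod_Q|a_v|^2}\le D^{|\partial Q|/2}\sum_U\omega_Q(U)\le C^\ell.\tag{9}$$
Below the transition, passing to the reference field cannot decrease $c_v$, and neither can then setting the outer indices to zero. Hence
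$$\max_x\mathbb E_Q|\phi_Q(x)|^2\le D^{2|Q|}e^{|Q|/D^2}\sum_U\omega_Q(U)\le C^\ell D^{2|Q|-|\partial Q|/2}e^{|Q|/D^2}.\tag{10}$$

### B. Individual networks vs. their average

Appendix C proves matching lower bounds on the free energy of a regular rectangle. Above and below the transition, respectively,
$$\mathbb E_Q\log|\phi_Q(0)|^2\ge\sum_{v\in Q}\log|a_v|^2-C\ell,\tag{11}$$
$$\mathbb E_Q\log\|\phi_Q\|^2\ge\big(2|Q|+|\partial Q|/2\big)\log D+|Q|/D^2-C\ell.\tag{12}$$

To use these bounds in an arbitrary environment, define for each block $B$
$$\Xi_B=\sup_{L\ne0}\Big[\log\mathbb E_B\|L\phi_B\|^2-\mathbb E_B\log\|L\phi_B\|^2\Big],$$
where $L$ ranges over linear maps on the outer legs. We claim that $\Xi_B$ is tame. The bound on its change under a change of $a_v$ follows from (6) and (T1).

Let $B$ be regular, let $\Gamma$ be its outer ring of sites, and put $Q=B\setminus\Gamma$. Applying (T1) at each site of $\Gamma$ gives
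$$\mathbb E_B\log\|L\phi_B\|^2\ge\mathbb E_Q\log\mathbb E_\Gamma\|L\phi_B\|^2-C\ell .$$
By (6), $\mathbb E_\Gamma\|L\phi_B\|^2=\sum_xb(x)|\phi_Q(x)|^2$ with weights $b(x)\ge0$.

- *Above the transition,* $|a_v|\ge1$, so $b(x)\le b(0)$. The sum is at least $b(0)|\phi_Q(0)|^2$, and its average is at most $b(0)\mathbb E_Q\|\phi_Q\|^2$. Now apply (9) and (11).
- *Below the transition,* exciting all edges inside the ring shows that $b(x)\ge\|L\|_2^2(D-1)^{|\Gamma|}$. Also $\mathbb E_B\|L\phi_B\|^2\le\|L\|_2^2\max_x\mathbb E_B|\phi_B(x)|^2$. Now apply (10) to $B$ and (12) to $Q$. The powers of $D$ agree, because each edge inside $B$ either lies in the ring or touches $Q$.

In both cases $\Xi_B\le C\ell$, which proves the claim.

Let $\mathcal R$ be a union of blocks $B_1,\dots,B_m$, and put $N_j=\mathbb E_{B_1\cup\dots\cup B_j}\|\psi\|^2$. Then $N_{j-1}$ has the form $\|L\phi_{B_j}\|^2$. By (T1) and (T2),
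$$\mathbb E_{B_j}(N_j/N_{j-1})^{1/\ell}\le Ce^{\Xi_{B_j}/\ell}.$$
Integrating the blocks in order, and then the fields by (5), gives
$$\mathbb E\left(\frac{\mathbb E_{\mathcal R}\|\psi\|^2}{\|\psi\|^2}\right)^{1/\ell}\le C^m.\tag{13}$$

We use this through the following **summation rule**. Suppose that $0\le f\le\sum_{\mathcal R}\Theta_{\mathcal R}$, where $\Theta_{\mathcal R}\geq0$ and the sum contains at most $C^m$ sets of $m$ blocks for each $m\ge1$. Suppose also that
$$\mathbb E_{\mathcal R}\Theta_{\mathcal R}\le\eta\,\exp\Big(-K\ell m+\sum_{B\subset\mathcal R}\zeta_B\Big)\,\mathbb E_{\mathcal R}\|\psi\|^2,\tag{14}$$
where $\zeta_B$ is tame and depends only on $B$ and its eight neighbors. If the absolute constant $K$ is large enough, then
$$\mathbb E\big(f/\|\psi\|^2\big)^{1/(2\ell)}\le\eta^{1/(2\ell)}.\tag{15}$$

To see this, split the blocks into nine classes with disjoint neighborhoods. Hölder's inequality and (5) give $\mathbb Ee^{\sum\zeta_B/\ell}\le C^m$. By Cauchy–Schwarz, Jensen's inequality, and (13),
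$$\mathbb E(\Theta_{\mathcal R}/\|\psi\|^2)^{1/(2\ell)}\le\eta^{1/(2\ell)}(Ce^{-K/2})^m .$$
Subadditivity of the fractional power now gives (15).

## IV. Volume law below the transition

View $\psi$ as a matrix $M$ between $\mathcal A$ and $\mathcal B$. In terms of Schatten norms, $e^{-S_2/2}=\|M\|_4^2/\|\psi\|^2$. We average tensors one at a time, following only the domain wall and the positive regions which it meets.

### A. Removing one tensor

Add ghost sites $(W+1,j)$ at the ends of the open legs, colored $\mathcal A$ or $\mathcal B$ according to their side. A *record* $\nu$ consists of:

- a set $R\subset\Lambda$ of revealed sites;
- a status, excited or not, for each edge touching $R$;
- a color $\mathcal A$ or $\mathcal B$ for each revealed site with an excited leg.

The other revealed sites are *vacant* and form a set $T$. Let $\psi_{\Lambda\setminus R}$ be the network left after deleting $R$. Restrict its new open indices according to their status, and assign each excited one to the side given by the color of its end in $R$. This defines a matrix $M_\nu$ with $\|M_\nu\|_4\le\|\psi_{\Lambda\setminus R}\|$.

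Revealing one more site $v$ gives children $\nu'$ of $\nu$. We claim that
$$\mathbb E_v\|M_\nu\|_4^2\le\sum_{\nu'}\kappa(\nu'|\nu)\,\|M_{\nu'}\|_4^2.\tag{16}$$
If $v$ is vacant and has $k$ closed legs, $\kappa=|a_v|^2D^{-k}$. Otherwise $\kappa=5D^{k_1+k_2/2}$. Here $k_1$ and $k_2$ count the excited edges from $v$ to earlier revealed or ghost sites of the same and of the opposite color, respectively.

To prove (16), split $A_v$ according to the set $I$ of its excited legs, so that $M_\nu=\sum_IM^I$. The terms with $I\ne\emptyset$ can be given independent random signs without changing the distribution. Expanding the trace and using Hölder's inequality gives
$$\tfrac12\sum_\pm\|M\pm N\|_4^4\le\big(\|M\|_4^2+3\|N\|_4^2\big)^2,$$
a case of uniform smoothness [9]. Iteration gives
$$\mathbb E_v\|M_\nu\|_4^2\le\|M^\emptyset\|_4^2+3\sum_{I\ne\emptyset}\mathbb E_v\|M^I\|_4^2 .$$

The term $M^\emptyset$ yields the vacant child. For the others, replacing $X_v$ by a Gaussian can only increase the fourth moment. Then $M^I=\sum_iG_i\otimes N_i$, where $i$ labels the bonds to unrevealed sites. The $G_i$ are independent $d_{\mathcal A}\times d_{\mathcal B}$ Gaussian matrices with a common variance at most one. Wick's theorem gives
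$$\mathbb E\Big\|\sum_iG_i\otimes N_i\Big\|_4^4\le2d_{\mathcal A}^2d_{\mathcal B}\|N_{\mathcal A}\|_4^4+d_{\mathcal A}d_{\mathcal B}^2\|N_{\mathcal B}\|_4^4,\tag{17}$$
where $N_\sigma$ has the index $i$ joined to side $\sigma$. The factor $2$ covers the third pairing of the real case, since
$$\sum_{ij}\operatorname{tr}(N_iN_j^T)^2\le\sum_{ij}\|N_iN_j^T\|_2^2=\|N_{\mathcal A}\|_4^4 .$$
Taking square roots in (17) proves (16).

### B. Following the domain wall

Call a $2\times2$ plaquette *active* if it contains a vacant site or both colors. Start from the empty record. While an active plaquette contains an unrevealed site of $\Lambda$, reveal the first such site in a fixed order. This produces a finite tree of records.

Let $\kappa(\nu)$ be the product of the weights along the path to $\nu$, and put $f_\nu=\kappa(\nu)\|M_\nu\|_4^2$. At an inner node write $f_\nu=q_\nu\sum_{\nu'}f_{\nu'}$. By (16), $q_\nu$ has mean at most one over the tensor revealed next. It does not depend on the $X_v$ revealed earlier.

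For a leaf $\nu$, let $\Theta_\nu$ be $f_\nu$ times the product of the $q$'s along its path. Integrating in the order of revealing gives
$$\|M\|_4^2=\sum_{\text{leaves}}\Theta_\nu,\qquad \mathbb E_R\Theta_\nu\le\kappa(\nu)\|\psi_{\Lambda\setminus R}\|^2.\tag{18}$$

The *wall edges* of a leaf are the edges of $\partial T$ and the edges joining opposite colors, including the one between two ghosts. Let $n$ be their number. Let $\mathcal R$ be the union of the $m$ blocks which meet $R$. Appendix D shows that $R$ is connected and contains $(W,y)$ and $(W,y+1)$, and that
$$|R\setminus T|\le Cn,\qquad \ell m\le C(\ell+n+|T|/\ell),\tag{19}$$
$$\sum_{\text{leaves}}z^ne^{-\epsilon|T|/2}\le(Cz)^{W+1}\qquad\text{for }z=O(D^{-1/2}).\tag{20}$$

Let $e(R)$ count the bonds inside $R$ and the open legs of $\psi$ at $R$. Each of these edges contributes at most $D$ to $\kappa(\nu)$. It contributes at most $D^{1/2}$ if it joins opposite colors, and $1$ if it touches $T$. All other edges touching $T$ are closed legs, which contribute $1/D$. Therefore
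$$\kappa(\nu)\le C^n\,D^{e(R)-(n-1)/2}\,e^{h(T)}.\tag{21}$$

We next bound the averaged norm from below. Call $v$ *atypical* if $|h_v|>3D^{-1/2}$, and let $N_U$ count the atypical sites in $U$. Use (6) on $R$ and fix all indices except those on the $e(R)$ edges above. The remaining sum is $D^{e(R)}$ times the mean of $\prod_Rc_v$ over uniform indices.

Require all those edges which touch an atypical site to be excited. This has probability at least $(1-1/D)^{4N_R}$, and it makes every $c_v\ge1$. At least $|T|-n-5N_R$ sites lie, together with their four neighbors, in the typical part of $T$. Expanding (6) shows that each of them contributes at least $1+(|a_v|^2-1)D^{-4}$. Thus
$$\mathbb E_R\|\psi\|^2\ge\|\psi_{\Lambda\setminus R}\|^2\,D^{e(R)}\exp\big[(D^{-2}-CD^{-5/2})|T|-n-CN_R/D\big].\tag{22}$$

Define
$$\zeta_B=\max_{U\subset B}\big[h(U)-(D^{-2}-\epsilon)|U|-|\partial U|\big]+CN_B/D .$$
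This function is tame. On a regular block the maximum is zero, while $N_B=0$ just below the transition and $N_B/D\le4\ell$ far below it.

Combine (18), (21), and (22), using $\sum_B|\partial(T\cap B)|\le n+8\ell m$. Then insert the factor $e^{-K\ell m}$ by means of (19) and $\epsilon\ell\gg1$. This gives
$$\frac{\mathbb E_{\mathcal R}\Theta_\nu}{\mathbb E_{\mathcal R}\|\psi\|^2}\le e^{-K\ell m+\sum\zeta_B}\;C^\ell D^{1/2}\,(CD^{-1/2})^n\,e^{-\epsilon|T|/2}.$$
Group the leaves by $\mathcal R$. By (20) and $\ell\le W$, condition (14) holds with $\eta=(C/D)^{W/2}$. The summation rule gives
$$\mathbb E\,e^{-S_2/(4\ell)}\le(C/D)^{W/(4\ell)} .$$
Part (a) follows from the inequalities of Jensen and Markov.

## V. Boundary law above the transition

We show that for every integer $t\ge10\ell$,
$$\mathbb E\,\tau(D^{2t})^{1/(4\ell)}\le D^{-ct/\ell}.\tag{23}$$
By reflection we may assume $H-y\ge W$. We may also assume $W,y>2t$, since otherwise the Schmidt rank is at most $D^{2t}$.

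### A. A low-rank approximation

Call the $t$ leftmost and $t$ rightmost bonds between rows $y$ and $y+1$ the *slits*. Fixing their indices to $z$ gives $\psi=\sum_z\psi_z$, with $D^{2t}$ terms. Replace each $\psi_z$ by a best rank-one approximation, chosen oddly under $\psi_z\to-\psi_z$. If $\Delta_z$ is the error, then
$$\tau(D^{2t})\le\Big\|\sum_z\Delta_z\Big\|^2\Big/\|\psi\|^2 .$$

For each slit bond and each nonzero value of its index, multiply the corresponding entries of the tensor below it by an independent sign. This preserves the distribution and gives the $\Delta_z$ uncorrelated signs. Hence
$$\mathbb E\,\frac{\|\sum_z\Delta_z\|^2}{\sum_z\|\Delta_z\|^2}\le1.\tag{24}$$

Let $\mathsf S$ swap side $\mathcal A$ between two copies. The Schmidt decomposition gives
$$\|(1-\mathsf S)\psi_z\otimes\psi_z\|^2=2\big(\|\psi_z\|^4-\|\psi_z\|_4^4\big)\ge2\|\Delta_z\|^4.\tag{25}$$

Expand $\psi_z\otimes\psi_z$ over pairs $(x,x')$ of index assignments. Let $\mathcal G$ be the set of edges excited in at least one copy. Consider the set of sites connected to a site carrying an open $\mathcal A$ leg through bonds of $\mathcal G$ outside the slits.

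Suppose that this set contains no site carrying an open $\mathcal B$ leg. Exchange $x$ and $x'$ on all edges touching it. The two assignments agree on the bonds leaving the set. The exchange is therefore an involution which preserves $\mathcal G$ and the product of the amplitudes, and acts as $\mathsf S$ on the open legs. So the terms with such a $\mathcal G$ cancel in $(1-\mathsf S)\psi_z\otimes\psi_z$.

For any other $\mathcal G$, a path runs from some site $(i,y+1)$, with $t<i\le W-t$, to the right boundary while staying above the cut. Put
$$d_i=\min(i,W+1-i),\qquad \Lambda'=(2\ell,W-2\ell]\times(y,H-2\ell].$$
The $\mathcal G$-component of $(i,y+1)$ within $\Lambda'$ then has extent at least $d_i/2$ in one coordinate direction.

Let $\mathcal L$ consist of the two rows and two columns containing the sides of $\Lambda'$. Call a site of $\Lambda'$ *marked* if it has a leg in $\mathcal G$, and either has a leg outside $\mathcal G$ or lies in $\mathcal L$. The sites along the outer boundary of the component are marked. They are connected when diagonal steps are allowed, and they include $(i,y+1)$.

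Thus every uncancelled term lies in the following event $\mathcal E$: for some $t<i\le W-t$, the marked cluster of $(i,y+1)$ has at least $d_i/2$ sites. Since $\mathcal E$ depends only on $\mathcal G$, we may restrict the expansion to $\mathcal E$.

Examine these clusters in order of increasing $d_i$, and stop after the first one which is large enough. A query reveals which legs of a site are excited in each copy. A successful run which finds $n$ marked sites has $n\ge t/2$ and makes at most $13n$ queries. So there are at most $C^n$ such runs.

The runs partition $\mathcal E$ into product events $\mathcal E_1\times\mathcal E_2$. Let $\psi_{z,\mathcal E_j}$ be the part of $\psi_z$ coming from assignments in $\mathcal E_j$. By (25),
$$\sum_z\|\Delta_z\|^2\le\sum_{\text{runs}}\Theta_{\rm run},\qquad\Theta_{\rm run}=2\sum_z\|\psi_{z,\mathcal E_1}\|\,\|\psi_{z,\mathcal E_2}\|.\tag{26}$$

### B. Weight of the remaining terms

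For a given run, let $\mathcal R$ consist of the blocks meeting the slits or the queried sites, together with their neighbors. It is a union of two connected sets, anchored at the two ends of the cut, and has $m\le Cn/\ell$ blocks.

By (6), the terms of $\mathbb E_{\mathcal R}\|\psi\|^2$ define a probability distribution $\pi$ on the indices touching $\mathcal R$. Cauchy–Schwarz gives
$$\mathbb E_{\mathcal R}\Theta_{\rm run}\le2\sqrt{\pi(\mathcal E_1)\pi(\mathcal E_2)}\;\mathbb E_{\mathcal R}\|\psi\|^2.\tag{27}$$

Define marking for a single assignment in the same way as for a pair. Let $B$ be a block meeting $\Lambda'$, and let $B^+$ be its $3\times3$ neighborhood of blocks. Given all other indices, those inside $B^+$ have law proportional to $\prod_{B^+}c_v$. If $B^+$ is regular, we claim that under this law
$$\Pr[\text{all sites of }P\text{ are marked}]\le C^\ell D^{-|P|/20}\tag{28}$$
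for every set $P\subset B$ of pairwise nonadjacent sites.

Remove the outer ring of $B^+$ to obtain $Q$. As in Section III B, the ring has its largest weight when all indices on $\partial Q$ vanish. The probability is therefore at most $\sum_x\prod_Qc_v/|a_v|^2$, summed over the assignments on the edges touching $Q$ which mark $P$.

Expand this sum as in (9). Given $U$, the indices not touching $U$ are independent and uniform. With at most $J(U)$ exceptions, each site of $P$ is marked with probability at most $4/D$, independently of the others. The sum is thus at most
$$D^{|\partial Q|/2}\sum_U\omega_Q(U)D^{(J(U)-|P|)/10},$$
and (8) gives (28).

Now let $\zeta_B$ be the maximum of $\log(D^{|P|/20}\Pr[\cdot])$ over these $P$ and all boundary indices. It is tame by (28) and (6).

A site marked for the pair is marked in at least one copy. Choose the best copy, the best checkerboard sublattice, and the best of the nine classes of blocks. This retains at least $n/36$ marked sites. The neighborhoods within a class are conditionally independent under $\pi$, so
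$$\sqrt{\pi(\mathcal E_1)\pi(\mathcal E_2)}\le D^{-n/1440}e^{\sum\zeta_B},$$
where $\zeta_B=0$ for blocks not meeting $\Lambda'$.

Sum (27) over the runs with a given $\mathcal R$. They all have $n\ge\max(t/2,c\ell m)$, so (14) holds with $\eta=D^{-ct}$. The summation rule, (24), and Cauchy–Schwarz prove (23).

### C. Entropy

Put $\chi_k=D^{20\ell k}$, and fix $c$ so that (23) reads $\mathbb E\tau(\chi_k)^{1/(4\ell)}\le\chi_k^{-c/\ell}$. Since $\tau\le1$ and $\chi_{k+1}\le\chi_k^2$, this gives the tail bound in (2), which is trivial for $\chi\le e^{D^3}$.

Markov's inequality also gives $\Pr[\tau(\chi_k)>\chi_k^{-2c}]\le e^{-k}$. Hence $\tau(\chi_k)\le\chi_k^{-2c}$ for all $k\ge k_*$, with a random $k_*\geq1$ of bounded mean. For $\alpha=2/(2+c)$, Hölder's inequality gives
$$\sum_jp_j^\alpha\le\chi_{k_*}^{1-\alpha}+\sum_{k\ge k_*}\chi_{k+1}^{1-\alpha}\tau(\chi_k)^\alpha\le\chi_{k_*}^{1-\alpha}+1 .$$
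Thus $\mathbb ES_\alpha\le C\ell\log D\le D^{5/2}$. This proves part (b).

## VI. Summary and Discussion

### A. Summary

At every large fixed bond dimension, the boundary entanglement drops from $W(\log D-O(1))$ to a value independent of $W$. The drop occurs within $D^{-10/3}$ of $\lambda=D^{-1}+\beta^{-1}D^{-3}$. This holds for real and complex tensors, both Haar and Gaussian.

### B. Context

It is instructive to compare this with the low-temperature expansion of the four-copy model of Ref. [1]. The comparison is not part of the proof. In that model, the positive configuration has weight $\mu^4$ and admits $2+4/\beta$ single-site excitations of weight about $D^{-2}$. A fully paired configuration has weight $1+O(D^{-4})$ and admits two. Equating their free energies gives
$$4\log\mu+(2+4/\beta)D^{-2}\approx2D^{-2},\qquad\text{that is,}\qquad \mu\approx1-\frac1{\beta D^2}.$$
The theorem gives the opposite sign. The four-copy average uses $\frac12\log\mathbb E|a_v|^4$ in place of $\mathbb E\log|a_v|^2$, and so overweights tensors with a large positive component.

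Several of our tools have earlier sources. Fractional moments are used in the spirit of Aizenman and Molchanov [10]. The exchange of copies is a form of disagreement percolation [11]. The induction in Appendix C follows Dobrushin [12]. Ref. [6] also removes tensors one at a time and exchanges copies, in the setting of PEPS norms.

We have not determined what happens inside the window. The random field suggests Imry–Ma rounding there [13]. We have also not optimized $D_0$, and the theorem does not cover the small bond dimensions simulated in Ref. [1].

### C. Practical implications

A state of Schmidt rank $\chi$ has fidelity at most $\sum_{j\le\chi}p_j\le(\chi e^{-S_2})^{1/2}$ with the normalized $\psi$. Below the transition, a boundary MPS of fidelity $1/2$ therefore needs $\chi\ge\frac14(e^{-C}D)^W$, with the probability stated in (a).

Conversely, every normalized state has an MPS approximation of bond dimension $\chi$ whose squared error is at most twice the sum of $\tau(\chi)$ over all cuts [14, Lemma 1]. Above the transition, $\chi\geq(2eH/\delta^2)^{D^3}$ therefore gives squared error at most $\delta$ with probability at least $1-\delta$.

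These statements concern the size of a faithful boundary MPS. They do not prove hardness for all algorithms, or convergence of a particular truncation routine.

## Appendix A: Elementary estimates

*Proof of (T1).* The ratio $\xi$ is a convex combination of the corresponding ratios for the coordinates of $f$. By convexity, it suffices to treat $\xi=|b+\langle w,X_v\rangle|^2$ with $|b|^2+\|w\|^2=1$. Unit marginals of $X_v$ are uniformly subgaussian and have uniformly bounded densities. This bounds the positive moments. Together with Chebyshev's inequality, it also gives, for $s\le1/4$,
$$\Pr[\xi\le s^2]\le C\min(s/\|w\|,\|w\|^2)\le Cs^{2/3}.$$
The negative moment follows.

*Proof of (T2).* By Jensen's inequality, the increments $\Delta_i$ of the Doob martingale of $F$ satisfy $\mathbb E[e^{c|\Delta_i|}\mid\text{past}]\le C$. They are centered, so $\mathbb E[e^{s\Delta_i}\mid\text{past}]\le e^{Cs^2}$ for $|s|\le c/2$. Multiply these bounds with $s=k/\ell$.

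*The field.* We have $h_v=\log|\mu+g_v/D|^2-\log r_v^2$. The variable $r_v^2$ is a scaled chi-square or beta variable of mean one, with fluctuations $O(D^{-2})$ and bounded negative moments of each fixed order. The scalar estimate above also applies to $\mu D+g_v$. Thus $\mathbb Ee^{c|h_v-h_v'|}\le C$ for every $\mu$, as needed in (5).

For $\mu\ge1/2$, expand the logarithms. Odd moments of $g_v$ vanish and $\mathbb Eg_v^2=2/\beta-1$, which gives (3). The same expansion gives $\|h_v-\bar h\|_{L^p}\le C_p/D$.

*Regularity.* The pointwise conditions follow from high moments and a union bound. For the second condition in (4), extend $\eta_v=h_v-\bar h$ to an i.i.d. field on $\mathbb Z^2$, and put $b=\lceil D^{3/2}\rceil$. Let $\eta'$ be the average of $\eta$ over $b$ consecutive horizontal translates, and $\eta''$ the average of $\eta'$ over $b$ vertical translates. Then
$$\eta_v-\eta_v'=j_v-j_{v+e_1},\qquad j_v=\sum_{i=0}^{b-1}\Big(1-\frac{i+1}b\Big)\eta_{v+ie_1}.$$
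Similarly, $\eta'_v-\eta''_v=j'_v-j'_{v+e_2}$.

Moment bounds for independent sums give $L^p$ norms $O(D^{-1/4})$ for $j$, $O(D^{-1})$ for $j'$, and $O(D^{-5/2})$ for $\eta''$. With probability $1-o(1)$, we therefore have $|j|,|j'|\le1/2$ and $|\eta''|\le1/(6\ell)$ on and next to $Q$. Summation by parts bounds $|\sum_U\eta_v|$ by $|\partial U|/2+|U|/(6\ell)\le|\partial U|$.

## Appendix B: Bounds on the statmech model

Split $\partial U$ into *contours*, its connected components in the dual lattice. Each contour $\gamma$ is the boundary of a unique finite set, its interior. The interior has at most $|\gamma|^2$ sites, and lies in $V$ because $V$ is solid. At most $C^k$ contours of length $k$ touch or enclose a given site.

Erase all contours of length at most $\log^2D$ by flipping their interiors, and call the resulting set $U^*$. Since $|\log u_v|\le2D^{-1/2}$, restoring $\gamma$ multiplies the weight by at most $D^{-|\gamma|/2}e^{2D^{-1/2}|\gamma|^2}$. There are $|V|$ possible contours of length four, and all others have length at least six. Summing over the erased contours thus gives a factor at most
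$$\exp\big[|V|(D^{-2}+CD^{-5/2})\big].$$

Restoring $\gamma$ raises $J$ by at most $3|\gamma|$, and only if $\gamma$ touches or encloses a site of $P$. The factor $D^{J/10}$ therefore costs at most a further $C^{|P|}$.

Next use $\log u_v=\tilde h_v-D^{-2}+O(D^{-5/2})$, and apply (4) to $V\setminus U^*$. (Far below, $\tilde h$ is constant.) The total weight with a given $U^*$ is at most
$$C^{|\partial V|+|P|}\,(eD^{-1/2})^{|\partial U^*|}D^{J(U^*)/10}e^{-\epsilon|V\setminus U^*|}.$$
Only long contours remain in $U^*$. For a large constant $C_0$,
$$\sum_{U^*}C_0^{-|\partial U^*|}\le\exp\big(C\ell^2\,2^{-\log^2D}\big)\le2 .$$
The full sum is consequently at most
$$C^{|\partial V|+|P|}\max_{U^*}\,(CD^{-1/2})^{|\partial U^*|}D^{J(U^*)/10}e^{-\epsilon|V\setminus U^*|}.\tag{B1}$$
For $P=\emptyset$ the maximum is at most one, which proves (7).

Now take $V=Q$, which has $|\partial Q|/2$ rows and columns in total. Call such a line *poor* if at least $\ell/4$ of its sites lie outside $U^*$. The number of poor lines is $p\le8|Q\setminus U^*|/\ell$.

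Every other line has two outermost edges of $\partial U^*$, and these do not touch $P$. Let $j$ count the remaining edges of $\partial U^*$, so that $|\partial U^*|=|\partial Q|-2p+j$.

Assign each site of $(P\cap\mathcal L)\setminus U^*$ to the line through it perpendicular to its line of $\mathcal L$. Each line receives at most two sites. A line which receives one and is not poor contains at least two of the $j$ edges. Hence $J(U^*)\le2j+2p$.

The expression maximized in (B1) is therefore at most
$$(CD^{-1/2})^{|\partial Q|}\,(CD^{-3/10})^j\,\big(D^{6/5}e^{-\epsilon\ell/8}\big)^p\le(CD^{-1/2})^{|\partial Q|}.$$
This proves (8).

## Appendix C: Free energy of the two phases

Fix fields for which $Q$ is regular. All probabilities in this appendix refer to the $X_v$.

### 1. Above the transition

For solid $U\subset Q$, put $Y_U=\phi_U(0)/\prod_Ua_v$. Given an assignment, fill the holes in the vertex set of each component of excited edges. The filled sets are disjoint or nested. Keeping the maximal ones gives
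$$Y_U=\sum_{\{V_i\}\ \text{disjoint in }U}\ \prod_iw(V_i).$$
The *polymers* $V_i$ are connected solid sets of at least two sites. The weight $w(V)$ is the part of $Y_V$ in which some component fills to $V$.

In such assignments, every site of $V$ adjacent to its complement has an excited leg. In the expansion of (6), the sites taking the second term thus avoid the boundary of $V$. Passing to the reference field and using (7) gives
$$\mathbb E|w(V)|^2\le D^{-|\partial V|/2}\sum_{U\subset V}\omega_V(U)\le(CD^{-1/2})^{|\partial V|}.$$

Call $V$ *small* if $|\partial V|\le8$, and let $\Phi(U)$ be the sum of $w(V)$ over small polymers in $U$. We claim that with probability $1-o(1)$, for all polymers $V\subset Q$ and all $U\subset Q$,
$$|w(V)|\le D^{-0.245|\partial V|},\qquad|\Phi(U)|\le|\partial U|.\tag{C1}$$

For $|\partial V|\ge500$, Markov's inequality bounds the total failure probability of the first estimate by $C\ell^2\sum_{k\ge500}(CD^{-0.01})^k=o(1)$. The remaining polymers have boundedly many sites. Iterating (T1) gives $\|w\|_{L^p}\le C_p\|w\|_{L^2}$ for them, and a high moment suffices.

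For the second estimate, fix a small shape and sum its weights over an interval of horizontal translates. This splits into at most three sums of independent centered terms, so its $L^p$ norm is $O(\sqrt\ell D^{-3/2})=O(D^{-0.3})$. With high probability all these interval sums are at most $D^{-1/4}$ in modulus. Each $\Phi(U)$ consists of $O(|\partial U|)$ of them. This proves (C1).

Assume (C1). We show by induction on $|U|$ that, for solid $U$ and any $v\in U$ adjacent to its complement,
$$Y_U=Y_{U\setminus v}\exp\big[\Phi(U)-\Phi(U\setminus v)+\theta\big],\qquad|\theta|\le1/\ell.\tag{C2}$$
Start from the identity
$$\frac{Y_U}{Y_{U\setminus v}}=1+\sum_{v\in V\subset U}w(V)\frac{Y_{U\setminus V}}{Y_{U\setminus v}} .$$
The sites of $V\setminus v$ can be removed one by one while the complement stays connected. By induction,
$$Y_{U\setminus V}/Y_{U\setminus v}=\exp\big[\Phi(U\setminus V)-\Phi(U\setminus v)+O(|V|/\ell)\big].$$

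For small $V$ this ratio is $1+O(D^{-1.47})$. In general the difference of the $\Phi$'s equals $-\Phi(V)$ up to $O(|\partial V|)$ small-polymer weights, so the ratio is at most $C^{|\partial V|}$ in modulus. Polymers which are not small have $|\partial V|\ge10$. Therefore
$$Y_U/Y_{U\setminus v}=1+\Phi(U)-\Phi(U\setminus v)+O(D^{-2.45}).$$
The difference of the $\Phi$'s here is $O(D^{-1.47})$, and $D^{-2.45}\ll1/\ell$. Taking the logarithm proves (C2).

Telescoping gives $\log|Y_Q|\ge-C\ell$ with probability $1-o(1)$. By (T1) and (T2), the mean satisfies the same bound. This is (11).

### 2. Below the transition

Consider attaching a tensor with $|a|\le2D$ and $k\ge1$ open legs to a normalized environment. Let $\rho$ be the density matrix on the contracted legs, and put $s=\langle0|\rho|0\rangle$. The new squared norm is $N=\operatorname{tr}A\rho A^\dagger$, with mean $D^k+(|a|^2-1)s$. For $\xi=N/\mathbb EN$ and fixed $p$,
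$$\|\xi-1\|_{L^p}^2\le C_p\frac{D^k\operatorname{tr}\rho^2+|a|^2s}{(\mathbb EN)^2}\le C_pD^{-k},\qquad\|1/\xi\|_{L^p}\le C_p.\tag{C3}$$

Indeed, the term of $N$ linear in $X$ has $L^p$ norm $O(|a|\sqrt s)$. Write a Gaussian as $G=rX$, with an independent radius satisfying $\mathbb Er^2=1$. The centered quadratic term is the conditional mean, given $X$, of its Gaussian counterpart. The latter has $L^p$ norm $O((D^k\operatorname{tr}\rho^2)^{1/2})$. This proves the first bound.

For the second, discard the row of $A$ whose open indices all vanish. By convexity in $\rho$, comparison with a chi-square variable gives $\|D^k/N\|_{L^{2p}}\le C_p$. Hence $\|1/\xi\|_{L^{2p}}\le C_pD$. The first bound makes $\Pr[\xi<1/2]$ smaller than any fixed power of $1/D$, and Cauchy–Schwarz completes (C3).

Since $\log\xi\ge(\xi-1)-(\xi-1)^2/\xi$, it follows that
$$\mathbb E\log\xi\ge-C\|\xi-1\|_{L^4}^2.\tag{C4}$$

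Build $\phi_Q$ row by row, from left to right. Each new site has $k\ge2$ open legs, and these numbers add up to $2|Q|+|\partial Q|/2$. Each step gives $\mathbb E\log N\ge k\log D-CD^{-2}$. This already proves (12) far below the transition.

Just below the transition, $|a_v|^2=D^2(1+O(D^{-1/2}))$. Use the preceding bound for the $O(\ell)$ sites within distance two of the boundary. At any other site $v$, (C3) and (C4) give
$$\mathbb E\log N_v\ge2\log D+(1-CD^{-1/2})\,\mathbb E\log(1+s_v)-CD^{-2}\,\mathbb E(\operatorname{tr}\rho_v^2+s_v).\tag{C5}$$
Let $v_1$ and $v_2$ be the left and lower neighbors of $v$. The site $v_1$ was added immediately before $v$.

To bound the purity, split $A_{v_1}$ into its $a$ and $X$ parts. This tensor has one open leg on each side of the cut defining $\rho_v$. Relative to its normalized environment, the $a$ part has fourth Schatten power at most $|a_{v_1}|^4s_{v_1}^2$. For the $X$ part, the mean of that power is at most $3D^3$ by (17), since restoring the missing Gaussian entry can only increase it. Also $N_{v_1}\ge D^2/2$ except with probability $O(D^{-2})$. Hence
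$$\mathbb E\operatorname{tr}\rho_v^2\le C(D^{-1}+\mathbb Es_{v_1}).\tag{C6}$$

Finally write $s_v=N'/N''$. Here $N''$ is the squared norm before $v$ is added, and $N'$ is the same norm with both legs into $v$ set to zero. Let $\mathbb E'$ average $X_{v_1}$ and $X_{v_2}$. Setting an index to zero never lowers the weights (6), so $\mathbb E'N'\ge D^{-2}\mathbb E'N''$.

Put $\xi'=N'/\mathbb E'N'$ and $\xi''=N''/\mathbb E'N''$. Then $s_v\ge D^{-2}\xi'/\xi''$. By (T1), $\xi'$ has bounded moments. By (C3) applied twice, $\|\xi''-1\|_{L^2}=O(D^{-1/2})$ and $1/\xi''$ has bounded moments. Using $1/\xi''\ge2-\xi''$ and $\log(1+x)\ge x-x^2/2$ gives
$$\mathbb E\log(1+s_v)\ge D^{-2}-CD^{-5/2}.\tag{C7}$$

Sum (C5) and insert (C6). The terms linear in $s_v$ are absorbed using $s_v\le2\log(1+s_v)$. Since $|Q|D^{-5/2}\le C\ell$, (C7) proves (12).

## Appendix D: Counting the domain walls

We consider only plaquettes which meet $\Lambda$. Initially just one is active, and it contains $(W,y)$ and $(W,y+1)$. Every plaquette activated later shares a site of $\Lambda$ with an earlier one. Hence $R$ is connected. At a leaf, each active plaquette contains a wall edge or four vacant sites. This gives $|R\setminus T|\le Cn$, and therefore $|\partial R|\le Cn$.

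If $R$ has extent less than $\ell$ in both directions, then $m\le4$. Otherwise, choose a site of $R$ in each of the $m$ blocks, and draw a square of radius $\lfloor\ell/2\rfloor$ around it. By connectedness, $R$ meets at least $\ell/2$ rows or columns of each square. Each such segment lies in $R$ or contains an edge of $\partial R$. The squares have bounded overlap, so $\ell m\le C(|\partial R|+|R|/\ell)$. This proves (19).

Link two wall edges if they are within lattice distance four, and call the resulting components *clusters*. The *root* cluster contains the edge between the two ghosts of opposite color. If vacant sites are linked by the same rule, the wall edges and vacant sites together form a connected set, because the active plaquettes do.

*The root has at least $W+1$ edges.* Enter the initial plaquette through the ghost edge, and follow edges with exactly one end colored $\mathcal A$. Each plaquette so entered within the rectangle formed by $\Lambda$ and the ghosts is active. It is therefore fully revealed and has an even number of such edges. The trail can leave this rectangle only on the left, top, or bottom, which takes at least $W+1$ edges.

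*Every other cluster has at least five edges.* It is within distance four of a vacant site, so it contains an edge of $\partial T$ and hence a whole contour. If it had only four edges, they would surround a single site $v$. This site cannot be colored, since its four vacant neighbors would leave it no excited leg. It cannot be vacant either. The plaquette which caused $v$ to be revealed was already active without it, and so contains a further wall edge.

We now encode a leaf. To *list* a cluster means to give its edges and the record within distance four of it. A cluster of $k$ edges through a given edge can be listed in at most $C^k$ ways.

First list the root. Then process the known vacant sites one at a time, in a fixed order of priority. At each, list all unlisted clusters within distance four. This also determines which sites within that distance are vacant. By connectedness, the procedure processes all of $T$ and determines the leaf.

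Give weight $z$ to each listed edge and $e^{-\epsilon/2}$ to each processed site. The total weight of the choices at one site is at most
$$e^{-\epsilon/2}\exp\Big(\sum_{k\ge5}(Cz)^k\Big)\le\exp\big(-\epsilon/2+O(D^{-5/2})\big)\le1.$$
So the continuations of any root have total weight at most one. Summing over roots gives $\sum_{k\ge W+1}(Cz)^k$, which proves (20).

## References

[1] J. Chen, J. Jiang, D. Hangleiter, and N. Schuch, *Sign problem in tensor network contraction*, arXiv:2404.19023.

[2] J. Gray and G. K.-L. Chan, *Hyper-optimized approximate contraction of tensor networks with arbitrary geometry*, arXiv:2206.07044.

[3] P. Hayden, S. Nezami, X.-L. Qi, N. Thomas, M. Walter, and Z. Yang, *Holographic duality from random tensor networks*, JHEP 11 (2016) 009.

[4] J. Jiang, J. Chen, N. Schuch, and D. Hangleiter, *Positive bias makes tensor-network contraction tractable*, arXiv:2410.05414.

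[5] M. McGinley, W. W. Ho, and D. Malz, *Measurement-induced entanglement and complexity in random constant-depth 2D quantum circuits*, arXiv:2410.23248.

[6] S. Cheng, *Bath-induced locality in random projected entangled pair states: classical simulability, sampling, and the sign problem*, arXiv:2612.16862.

[7] R. Vasseur, A. C. Potter, Y.-Z. You, and A. W. W. Ludwig, *Entanglement transitions from holographic random tensor networks*, Phys. Rev. B 100, 134203 (2019).

[8] T. Matsuo and M. Ohzeki, *Entangled by Geometry: From Random Quantum Circuits to Random Tensor Networks*, arXiv:2612.12874.

[9] K. Ball, E. A. Carlen, and E. H. Lieb, *Sharp uniform convexity and smoothness inequalities for trace norms*, Invent. Math. 115, 463 (1994).

[10] M. Aizenman and S. Molchanov, *Localization at large disorder and at extreme energies: an elementary derivation*, Commun. Math. Phys. 157, 245 (1993).

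[11] J. van den Berg, *A uniqueness condition for Gibbs measures, with application to the 2-dimensional Ising antiferromagnet*, Commun. Math. Phys. 152, 161 (1993).

[12] R. L. Dobrushin, *Estimates of semi-invariants for the Ising model at low temperatures*, Amer. Math. Soc. Transl. Ser. 2, 177, 59 (1996).

[13] Y. Imry and S.-k. Ma, *Random-field instability of the ordered state of continuous symmetry*, Phys. Rev. Lett. 35, 1399 (1975).

[14] F. Verstraete and J. I. Cirac, *Matrix product states represent ground states faithfully*, Phys. Rev. B 73, 094423 (2006).
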